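# Asymptotically good relaxed locally decodable codes have query complexity Θ(log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the query complexity of binary relaxed locally decodable and correctable codes with constant rate and constant decoding radius. We construct explicit linear codes of rate $1-\varepsilon$ with $O(\log n)$ queries, improving the $(\log n)^{2+o(1)}$ bound of Cohen and Yankovitz. We prove a matching $\Omega(\log n)$ lower bound for arbitrary codes and adaptive decoders with two-sided error, improving the $\Omega(\log n/\log\log n)$ bound of Goldberg, Gur and Saraogi. The upper bound also holds in the error-correcting data structure model of Chen, Grigorescu and de Wolf, where most queries must still be answered under constant noise.

## 1. Introduction

Logarithms are to base 2. A map $C:\{0,1\}^k\to\{0,1\}^n$ is a **$(q,\delta)$-relaxed locally decodable code (RLDC)** if a randomized decoder $D$, making at most $q$ possibly adaptive queries, satisfies the following for all messages $x$ and indices $i$.

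- *Completeness:* $\Pr[D^{C(x)}(i)=x_i]\ge 2/3$.
- *Soundness:* if $w$ is within Hamming distance $\delta n$ of $C(x)$, then $\Pr[D^w(i)\in\{x_i,\bot\}]\ge 2/3$.

A **relaxed locally correctable code (RLCC)** is defined in the same way, with the codeword bits $C(x)_i$ as targets. A linear RLCC, encoded systematically, is an RLDC. Both error probabilities can be reduced to $\xi$ by making $O(\log(1/\xi))$ runs and outputting a bit only if more than half of them do.

Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan [1] introduced RLDCs and obtained length $k^{1+\eta}$ with constantly many queries, for every $\eta>0$. Chen, Grigorescu and de Wolf [2] used these codes to build error-correcting data structures, which inherit the superlinear length. The basic question is how many queries are needed when the length is linear. For constant rate and radius, the previous bounds were as follows.

| Source | Queries |
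|---|---|
| Gur, Ramnarayan, Rothblum [3] | $(\log n)^{O(\log\log n)}$ suffice |
| Cohen, Yankovitz [4] | $(\log n)^{O(\log\log\log n)}$ suffice |
| Kumar, Mon [5] | $O(\log^{69}n)$ suffice |
| Cohen, Yankovitz [6] | $(\log n)^{2+o(1)}$ suffice |
| Gur, Lachish [7]; Dall'Agnol, Gur, Lachish [8] | $\tilde\Omega(\sqrt{\log n})$ are needed |
| Goldberg, Gur, Saraogi [9, 10] | $\Omega(\log n/\log\log n)$ are needed |

Closing the remaining quadratic gap is the open problem posed in [9]. We close it from both sides.

**Theorem 1.** There is an absolute constant $a$ such that, for every $\varepsilon\in(0,1/2]$ and $n\ge2$, there is a binary linear $(\varepsilon^{-a}\log n,\ \varepsilon^{a})$-RLCC of length $n$ and rate at least $1-\varepsilon$. Its corrector is nonadaptive and has perfect completeness. A parity-check matrix can be computed in polynomial time.

**Theorem 2.** There is an absolute constant $c>0$ such that every $(q,\delta)$-RLDC $C:\{0,1\}^k\to\{0,1\}^n$ satisfies
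$$q\ \ge\ c\,\frac{\lfloor\log(\delta n)\rfloor}{\log(2n/k)}.$$

So the optimal query complexity at constant rate and radius is $\Theta(\log n)$. This also holds for nonlinear RLCCs. By the Sauer–Shelah lemma, a constant-rate code shatters $\Omega(n)$ coordinates, so a constant-rate RLCC contains a constant-rate RLDC.

Call an index **lost** in a corrupted word if the decoder returns its correct value with probability less than $2/3$. The model of [2] also requires that few indices be lost. This does not follow from completeness and soundness: a decoder that aborts at the first inconsistency may lose every index under random noise. We obtain the stronger guarantee with the same query complexity.

**Theorem 3.** For every $\varepsilon\in(0,1/2]$ there are $\delta,B>0$ such that, for every $n\ge2$, some binary linear code of length $n$ and rate at least $1-\varepsilon$ has the following property. For every $\lambda\in(0,1/2]$ it has a relaxed corrector with radius $\delta$ and $\lambda^{-B}\log n$ queries that loses at most $\lambda n$ indices in any word within the radius.

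An **error-correcting data structure** [2] is defined like an RLDC, with the answers to the data structure's queries as targets, and with at most a $\lambda$ fraction of these queries lost. Chen, Grigorescu and de Wolf asked which data structures can be made error-correcting.

**Corollary 4.** Suppose a static problem has a deterministic data structure with $S\ge2$ bits and $t$ adaptive bit-probes. For every $\lambda\in(0,1/2]$, it has an error-correcting data structure with $O(S)$ bits and $(t\log S/\lambda)^{O(1)}$ bit-probes. The radius and the implied constants are absolute.

For example, rank and predecessor on $s$-subsets of $[n]$ have error-correcting data structures with $O(s\log n)$ bits and $\operatorname{polylog}n$ probes. We do not optimize the exponent in this corollary.

### Ideas

**Upper bound.** We follow the zooming strategy of [5, 6]. The corrector certifies that errors are sparse in smaller and smaller sets, ending at the target coordinate. Those papers impose a separate code at each of about $\log n$ scales. Each code can afford redundancy only about $1/\log n$, so each scale costs about $\log n$ queries.

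We make one set of constraints serve a constant fraction of all the scales. The coordinates carry a bounded-degree structure containing overlapping expanders of every size from $n^{8/11}$ to $n$, up to constant factors. These expanders exist because a cyclic shift and a truncated shift differ by a matrix of rank one. A bivariate lifted code [11] absorbs that difference. We then recurse, and the query costs decrease geometrically.

The expansion proof uses the subgroup-angle method of Dymara–Januszkiewicz and Ershov–Jaikin-Zapirain (see [12]). The groups are of the kind used by Kaufman and Oppenheim [13] and, for codes, by Dinur, Liu and Zhang [14].

**Lower bound.** As in [7–10], we decode from a random sample of coordinates after guessing the heavily queried ones. From [10] we take importance weighting and the use of Fano's inequality. For an adaptive decoder the heavy set depends on the codeword, and naming it directly costs a logarithmic factor. We remove this loss with Talagrand's majorizing measure theorem.

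Throughout, $\operatorname{dens}_F(E)=|E\cap F|/|F|$. We omit $F$ when it is the whole ground set. A *test* is a randomized nonadaptive procedure that reads some coordinates and accepts or rejects.

## 2. One code for many scales

Fix an integer $h\ge10$, and put
$$\rho=2^{-h},\qquad Q=2^{16h},\qquad \gamma=\rho^4,\qquad \kappa=32h(3/4)^h,\qquad \mathbb F=\mathbb F_Q .$$

### 2.1 The local codes

Let $\mathcal B$ consist of the functions $f:\mathbb F\to\mathbb F_2$ with $\sum_a a^sf(a)=0$ for $0\le s<\rho Q$, where $0^0=1$. By the Vandermonde determinant, every nonzero word of $\mathcal B$ has weight greater than $\rho Q$.

Let $\mathcal B_2$ consist of the functions $f:\mathbb F^2\to\mathbb F_2$ such that $a\mapsto f(a,\alpha a+\beta)$ lies in $\mathcal B$ for all $\alpha,\beta\in\mathbb F$. Both codes are invariant under translations of their domains. The following count is essentially that of Guo, Kopparty and Sudan [11].

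**Lemma 5.** The codimensions of $\mathcal B$ and $\mathcal B_2$ are at most $\kappa Q$ and $\kappa Q^2$, respectively.

*Proof.* One $\mathbb F$-linear equation amounts to $16h$ binary equations. This gives the first bound, since $16h\rho\le\kappa$.

The equations defining $\mathcal B_2$ have coefficient functions
$$a^s\,\mathbf 1[b=\alpha a+\beta]=a^s\Big(1+\prod_{0\le i<16h}\big(b^{2^i}+(\alpha a)^{2^i}+\beta^{2^i}\big)\Big).$$
These lie in the span of the monomials $a^{s+u}b^v$, where $s<\rho Q$ and $u,v<Q$ have disjoint binary supports.

There are $3^h$ choices for the top $h$ bits of $u$ and $v$. There are $\rho Q$ choices for the low part of $v$, and fewer than $2\rho Q$ for the sum of $s$ and the low part of $u$. So the span has dimension at most $2(3/4)^hQ^2$ over $\mathbb F$. Multiplying by $16h$ gives the second bound. ∎

### 2.2 Cyclic and truncated shifts

Fix $m\ge1$. Let $L=3m$ and $Z=\mathbb F^L$, with basis $e_0,\dots,e_{L-1}$. The symbol $\equiv$ denotes congruence modulo 3. For $i\in\mathbb Z/3$ and $d\ge1$, define
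$$N_{i,d}\,e_p=\mathbf 1[p\equiv i]\;e_{(p-d)\bmod L},\qquad N'_{i,d}\,e_p=\mathbf 1[p\equiv i,\ p\ge d]\;e_{p-d}.$$
Both families satisfy
$$N_{i',d'}N_{i,d}=\mathbf 1[i'\equiv i-d]\;N_{i,d+d'}.\tag{1}$$

For $d\not\equiv0$ these operators square to zero. For such $d$ and $a\in\mathbb F$, put
$$g_{i,d}(a)=I+aN_{i,d},\qquad g'_{i,d}(a)=I+aN'_{i,d},\qquad \mathbf g_{i,d}(a)=\big(g_{i,d}(a),g'_{i,d}(a)\big).$$
Each is a homomorphism from $(\mathbb F,+)$. Write $X_i,X_i',\mathbf X_i$ for the case $d=1$, and put $Y_i=g_{i,L-1}$.

Let $\Gamma\le GL(Z)\times GL(Z)$ be generated by all the $\mathbf X_i(a)$. Let $G$ and $G'$ be its first and second projections.

If $A^2=B^2=0$, the commutator $[g,g_1]=gg_1g^{-1}g_1^{-1}$ satisfies
$$[I+A,I+B]=I+AB-BA+BAB-ABA+ABAB.\tag{2}$$
Together with (1), this gives
$$[\mathbf g_{i-d,d'}(a),\mathbf g_{i,d}(b)]=\mathbf g_{i,d+d'}(ab)\qquad\text{whenever } d\equiv d'\not\equiv0.\tag{3}$$
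In particular, $[\mathbf X_{i-1}(a),\mathbf X_i(b)]=\mathbf g_{i,2}(ab)$. By (1), the subgroup $\mathbf g_{i,2}(\mathbb F)$ commutes with both $\mathbf X_{i-1}(\mathbb F)$ and $\mathbf X_i(\mathbb F)$.

For $0\le j<L$ and $b\in\mathbb F\setminus\{0\}$, define
$$S_{j,b}=\{z\in Z: z_j=b,\ z_p=0\text{ for all }p>j\},\qquad V_{j,b}=G\times S_{j,b}.$$

**Lemma 6.** The group $G$ contains every $Y_i(a)$, and $Q^{8m}/2\le|G|\le Q^{8m}$. The action $(g,g')(U,z)=(gU,g'z)$ of $\Gamma$ on each $V_{j,b}$ is transitive.

*Proof.* By (3) and induction, $\Gamma$ contains every $\mathbf g_{i,d}(a)$ with $d\not\equiv0$. Indeed, write $d=1+(d-1)$ if $d\equiv2$, and $d=2+(d-2)$ if $d\equiv1$ and $d\ge4$. In particular $Y_i(a)\in G$.

Make $Z$ a free module over $R=\mathbb F[t]/(t^m-1)$, with basis $e_0,e_1,e_2$, by letting $t$ shift cyclically by three places. The $g_{i,d}(a)$ are then exactly the elementary matrices whose off-diagonal entry is a monomial. Since $R$ is a finite commutative ring, they generate $SL_3(R)$. Hence
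$$|G|=Q^{8m}\prod_f(1-Q^{-2\deg f})(1-Q^{-3\deg f}),$$
where $f$ ranges over the distinct monic irreducible factors of $t^m-1$. At most $Q^d$ of these have degree $d$. So the product is at least $1-\sum_{d\ge1}(Q^{-d}+Q^{-2d})\ge1/2$.

The group $G$ is perfect, because each generator $g_{i,1}(a)=g_{i,L+1}(a)$ is a commutator. The group $G'$ is unitriangular, hence solvable. A sufficiently late term of the derived series of $\Gamma$ is therefore $G\times\{I\}$. It follows that $\Gamma=G\times G'$.

The group $G'$ preserves $S_{j,b}$. It remains to move any $z\in S_{j,b}$ to $be_j$. For $1\le d\le j$ and $a\in\mathbb F$, we claim that $G'$ has an element $I+M$ such that $M$ lowers all indices by at least $d$, and $Me_j$ has coefficient $a$ at $e_{j-d}$.

If $d\not\equiv0$, take $g'_{j,d}(a)$. If $d\equiv0$, use (2) with $A=aN'_{j-1,d-1}$ and $B=N'_{j,1}$. Then $ABe_j=ae_{j-d}$ and $BAe_j=0$, and the longer products lower indices by more than $d$. This proves the claim.

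Such an element adds $ab$ to coordinate $j-d$ of $z$ and fixes all higher coordinates. We can therefore clear coordinates $j-1,j-2,\dots,0$ in turn. ∎

### 2.3 Expansion

A **mixing line** of type $i$ is an orbit of $\mathbf X_i(\mathbb F)$, parametrized as $a\mapsto(X_i(a)U,X_i'(a)z)$. It has $Q$ points. The lines of each type partition $V_{j,b}$.

**Lemma 7.** Let $E\subseteq V=V_{j,b}$ have density at most $\gamma$. Then at least a $\operatorname{dens}(E)/6$ fraction of the mixing lines in $V$ contain between $1$ and $\rho Q$ points of $E$.

*Proof.* Put $\theta=Q^{-1/2}=\rho^8$. We use three kinds of orthogonal projections on $\mathbb C^V$. Let $P_i$ average over lines of type $i$. Let $P_{il}$ average over orbits of the group generated by $\mathbf X_i(\mathbb F)$ and $\mathbf X_l(\mathbb F)$. Let $P$ average over $V$.

*Step 1: spectral bounds.* Let $l=i-1$. Decompose $\mathbb C^V$ according to the characters $\psi:\mathbb F\to\{\pm1\}$ of $\mathbf g_{i,2}(\mathbb F)$. Each component is invariant under $\mathbf X_i$ and $\mathbf X_l$.

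On the trivial component, $P_i$ and $P_l$ commute, and their product is $P_{il}$. On any other component, $P_{il}=0$ and
$$\mathbf X_i(a)\mathbf X_l(a')=\psi(aa')\,\mathbf X_l(a')\mathbf X_i(a).$$
Multiplying by $P_i$ on both sides and averaging over $a$ gives $P_i\mathbf X_l(a')P_i=0$ for $a'\ne0$. So $P_iP_lP_i=P_i/Q$ on that component. Therefore
$$\|P_iP_l-P_{il}\|\le\theta.\tag{4}$$

On the nontrivial components, $\|P_i+P_l\|\le1+\|P_iP_l\|\le1+\theta$. On the trivial one, $P_i+P_l$ has integer eigenvalues. Thus the positive semidefinite operator $D_{il}=2I-P_i-P_l$ has no eigenvalue in $(0,1-\theta)$.

Put $\Delta=\sum_i(I-P_i)$. Then
$$\Delta^2=\sum_{i<l}D_{il}^2-\Delta\ \succeq\ 2(1-\theta)\Delta-\Delta=(1-2\theta)\Delta.$$
By transitivity, the kernel of $\Delta$ consists of the constants. Hence $\Delta\succeq(1-2\theta)(I-P)$. For $f$ in the range of $P_{01}-P$, this says that $\|f\|^2-\|P_2f\|^2\ge(1-2\theta)\|f\|^2$. Therefore
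$$\|P_2P_{01}-P\|\le\sqrt{2\theta}.\tag{5}$$

*Step 2: sets that are dense on their lines are large.* Let $\beta=\rho/6$. Suppose a nonempty set $E'$ has density at least $\beta$ on every line it meets. Let $O$ be an orbit of $\langle\mathbf X_0,\mathbf X_1\rangle$ meeting $E'$, and let $f=\mathbf 1_{E'\cap O}$. By (4),
$$\beta^2\|f\|^2\le\langle P_0f,P_1f\rangle\le(\operatorname{dens}_O(E')+\theta)\|f\|^2.$$
So $E'$ has density at least $\beta^2-\theta$ in every such orbit. The same argument with $f=\mathbf 1_{E'}$ and (5) gives
$$\operatorname{dens}(E')\ge\beta(\beta^2-\theta)-\sqrt{2\theta}\ge\rho^3/216-2\rho^4>\gamma.$$

*Step 3: pruning.* Start with $E$. Repeatedly find a line containing at least one but fewer than $\beta Q$ of the remaining points, and delete those points. By Step 2, this deletes all of $E$. Each line is used at most once.

At most $3|E|/(\rho Q)$ lines originally contained more than $\rho Q$ points of $E$. They account for at most $|E|/2$ deletions. So at least $|E|/(2Q)$ lines originally contained between $1$ and $\rho Q$ points. There are $3|V|/Q$ lines in total. ∎

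### 2.4 The code

Let $\Omega=G\times Z$. Define $\mathcal C$ to consist of the functions $f:\Omega\to\mathbb F_2$ satisfying the following conditions for every $(U,v)\in\Omega$.

1. For $i=1,2$, the word $a\mapsto f(X_i(a)U,\,X_i(a)v)$ lies in $\mathcal B$.
2. The word $(a,b)\mapsto f(X_0(a)U,\,X_0(a)v+be_{L-1})$ lies in $\mathcal B_2$.
3. For $i=0,1,2$, the word $a\mapsto f(Y_i(a)U,\,Y_i(a)v)$ lies in $\mathcal B$.
4. The word $a\mapsto f(U,\,v+ae_0)$ lies in $\mathcal B$.

Each of these seven families comes from a free action of $\mathbb F$ or $\mathbb F^2$ on $\Omega$. For condition 2, this uses the fact that $X_0(a)$ fixes $e_{L-1}$. By translation invariance, each family imposes just one copy of its local code per orbit. Lemma 5 gives
$$\operatorname{codim}\mathcal C\le7\kappa|\Omega|.\tag{6}$$

For $c\in Z$, **chart $c$** is the relabelling of $\Omega$ that gives the name $(U,z)$ to the point $(U,Uc+z)$. In this chart, a word $f$ becomes $f_c(U,z)=f(U,Uc+z)$.

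The next lemma is the key to the construction. The fixed constraints above supply the mixing-line checks in all charts at once.

**Lemma 8.** Let $f\in\mathcal C$ and $c\in Z$. The restriction of $f_c$ to every mixing line lies in $\mathcal B$. So do its restrictions to the lines $a\mapsto(Y_i(a)U,Y_i(a)z)$ and $a\mapsto(U,z+ae_0)$.

*Proof.* Put $v=Uc+z$. For $g\in G$ we have $f_c(gU,gz)=f(gU,gv)$. Since $X_i'=X_i$ for $i=1,2$, conditions 1, 3 and 4 handle everything except mixing lines of type 0.

For these, $X_0'(a)z=X_0(a)z+az_0e_{L-1}$, because the characteristic is 2. Hence
$$f_c(X_0(a)U,X'_0(a)z)=f(X_0(a)U,\ X_0(a)v+az_0e_{L-1}).$$
This is the restriction of the word in condition 2 to the line $b=z_0a$. ∎

### 2.5 The tests

Put $V_j=\bigcup_{b\neq0}V_{j,b}$ and $V_{-1}=G\times\{0\}$. Then $|V_j|\le Q|V_{j-1}|$ and $|V_{L-1}|\ge|\Omega|/2$. The sets
$$F_c=\{(U,Uc):U\in G\},\qquad c\in Z,$$
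partition $\Omega$. In chart $c$, the set $F_c$ is $V_{-1}$.

Define the **climbing line** from $(U,z)\in V_{j-1}$ to be $a\mapsto(U,ae_0)$ if $j=0$, and $a\mapsto(Y_{j-1}(a)U,Y_{j-1}(a)z)$ if $1\le j<L$. In the latter case, $Y_{j-1}(a)z$ has coordinate $az_{j-1}$ at position $j$ and vanishes above it. So for each fixed $a\ne0$, moving to the point with parameter $a$ is an injection from $V_{j-1}$ into $V_j$.

For $0\le j<L$, the test $T_{c,j}$ works in chart $c$. It reads the following lines and rejects if any of the restrictions is outside $\mathcal B$:

- the climbing line from a uniformly random point of $V_{j-1}$;
- for every $b\ne0$ and every type $i$, a uniformly random mixing line of that type in $V_{j,b}$.

The test makes at most $3Q^2$ queries. By Lemma 8, it always accepts codewords.

**Proposition 9.** Let $w$ differ from a word of $\mathcal C$ exactly on $E$. Put $r(c)=\max_j\Pr[T_{c,j}\text{ rejects }w]$.

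(a) If $\operatorname{dens}(E)\le Q^{-2}$, then $r(c)\ge Q^{-4}\operatorname{dens}_{F_c}(E)$ for every $c$.

(b) For every $E$, we have $\mathbb E_c\,r(c)\le Q^4\sqrt{\operatorname{dens}(E)}$.

*Proof.* Let $\sigma_j=\sigma_j(c)$ be the density of $E$ in $V_j$, in chart $c$.

(a) We have $\sigma_{L-1}\le2Q^{-2}\le\gamma/Q$. Take the least $j\ge0$ with $\sigma_j\le\gamma/Q$. Either $j=0$ or $\sigma_{j-1}>\gamma/Q$. In both cases $\sigma_{j-1}\ge(\gamma/Q)\sigma_{-1}$.

The density of $E$ is at most $\gamma$ in every $V_{j,b}$, and at least $\sigma_j$ in one of them. A line with between $1$ and $\rho Q$ errors causes rejection. So Lemma 7 gives $r(c)\ge\sigma_j/6$.

The climbing line starts at an error with probability $\sigma_{j-1}$. Each of its other points is an error with probability at most $Q\sigma_j$. A line with exactly one error causes rejection, so $r(c)\ge\sigma_{j-1}-Q^2\sigma_j$.

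Combining these bounds gives $\sigma_{j-1}\le7Q^2r(c)$. Hence $r(c)\ge\gamma\sigma_{-1}/(7Q^3)\ge Q^{-4}\sigma_{-1}$.

(b) Each query of $T_{c,j}$ is uniform on a subset of $V_{j-1}$ or $V_j$ of density at least $1/Q$. Thus $r(c)\le3Q^3\max_{j\ge-1}\sigma_j(c)$.

Let $\Lambda_j=\operatorname{span}(e_0,\dots,e_j)$, with $\Lambda_{-1}=\{0\}$, and define
$$M(U,v)=\max_{j\ge-1}\ \mathbb E_{z\in\Lambda_j}\mathbf 1_E(U,v+z).$$
These averages are over nested partitions of $\Omega$. Doob's $L^2$ maximal inequality therefore gives $\mathbb E M\le2\sqrt{\operatorname{dens}(E)}$.

Since $V_j$ is at least half of $G\times\Lambda_j$, we have $\max_j\sigma_j(c)\le2\,\mathbb E_UM(U,Uc)$. For uniform $U$ and $c$, the point $(U,Uc)$ is uniform in $\Omega$. Hence $\mathbb E_c\,r(c)\le12Q^3\sqrt{\operatorname{dens}(E)}$, which proves (b). ∎

## 3. Proof of Theorem 1

We first extend Proposition 9 to all lengths.

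**Proposition 10.** There is an absolute constant $a_0$ with the following property. Let $\varepsilon\in(0,1/2]$, $\tau=\varepsilon^{a_0}$ and $n\ge1$. There exist

- a binary linear code of length $n$ and codimension at most $\varepsilon n$;
- a partition of $[n]$ into blocks of size at most $n^{3/4}$;
- for each block, at most $\log n$ tests, each making at most $1/\tau$ queries and always accepting codewords.

They satisfy the following. Let $w$ differ from a codeword exactly on $E$. Let $r_F$ be the largest rejection probability among the tests of block $F$, or $0$ if it has none.

(a) If $\operatorname{dens}(E)\le\tau$, then $r_F\ge\tau\operatorname{dens}_F(E)$ for every block $F$.

(b) If $F$ is the block of a uniformly random coordinate, then $\mathbb E\,r_F\le\tau^{-1}\sqrt{\operatorname{dens}(E)}$.

*Proof.* Take the least $h\ge10$ with $7\kappa\le\varepsilon/2$. Then $Q=\varepsilon^{-O(1)}$, so we can choose $a_0$ to ensure $\tau\le\varepsilon/(4Q^{13})$.

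If $n<2Q^{11}/\varepsilon$, take the whole space, singleton blocks and no tests. Here $\tau n<1$, so the hypothesis of (a) forces $E=\varnothing$.

Otherwise, take the largest $m$ with $Q^{11m}\le\varepsilon n/2$. By Lemma 6,
$$\frac{\varepsilon n}{4Q^{11}}\le|\Omega|\le\frac{\varepsilon n}2.$$
Place $\lfloor n/|\Omega|\rfloor$ copies of $\mathcal C$ on disjoint coordinates, and require the remaining coordinates to be zero. By (6), the codimension is at most $\varepsilon n$.

In each copy, use the blocks $F_c$, which have size $|G|\le n^{8/11}$, with their $L\le\log n$ tests. Each remaining coordinate is a singleton block, whose test checks that the bit is zero.

If $\operatorname{dens}(E)\le\tau$, then $E$ has density at most $Q^{-2}$ in every copy. So (a) follows from Proposition 9(a). Part (b) follows from Proposition 9(b) and concavity of the square root. Both estimates are immediate for the singleton blocks. ∎

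**The code.** For $s\ge0$, put
$$\varepsilon_s=\frac{\varepsilon}{(s+1)(s+2)},\qquad\tau_s=\varepsilon_s^{a_0}.$$
Apply Proposition 10 to $[n]$ with parameter $\varepsilon_0$. Apply it to every resulting block with parameter $\varepsilon_1$, and so on. Stop at the first depth $s^*$ at which all blocks are singletons.

Impose all the resulting constraints. The total codimension is at most $\sum_s\varepsilon_sn\le\varepsilon n$. Every field and group used has size at most $n$, so the constraints can be listed in polynomial time.

**The corrector.** A coordinate $u$ determines a chain of blocks
$$[n]=F_0\supseteq F_1\supseteq\dots\supseteq F_{s^*}=\{u\}.$$
Its *stage-$s$ tests* are the tests of the block $F_{s+1}$ inside $F_s$. There are at most $\log|F_s|\le(3/4)^s\log n$ of them.

Run each stage-$s$ test $\lceil2/(\tau_s\tau_{s+1})\rceil$ times. Output $\bot$ if any run rejects, and output $w_u$ otherwise. The number of queries is at most
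$$1+3\log n\sum_{s\ge0}(3/4)^s\,\tau_{s+1}^{-3}\ \le\ \varepsilon^{-O(1)}\log n.$$

Perfect completeness is immediate. For soundness, suppose that the error set $E$ has density at most $\tau_0$ and contains $u$. Its density in $F_{s^*}$ is 1. So for some $s$,
$$\operatorname{dens}_{F_s}(E)\le\tau_s\qquad\text{and}\qquad\operatorname{dens}_{F_{s+1}}(E)>\tau_{s+1}.$$
By Proposition 10(a), some stage-$s$ test rejects with probability at least $\tau_s\tau_{s+1}$. The corrector therefore outputs $\bot$ with probability at least $1-e^{-2}>2/3$. Since $\tau_0=\varepsilon^{O(1)}$, this proves Theorem 1. ∎

## 4. Proof of Theorem 2

We use the following form of the majorizing measure theorem.

**Theorem (Talagrand [15]).** There is an absolute constant $C_0$ with the following property. Every finite nonempty $T\subset\mathbb R^n$ has subsets $T_r$, for $r\ge1$, with $|T_r|\le2^{2^r}$, such that every $\mu\in T$ satisfies
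$$\sum_{r\ge1}2^{r/2}\min_{\pi\in T_r}\|\mu-\pi\|_2\ \le\ C_0\,\mathbb E\max_{\mu'\in T}\langle g,\mu'\rangle .$$
Here $g$ is a standard Gaussian vector.

After multiplying $q$ by a constant, assume that both error probabilities of the decoder are at most $1/100$. Completeness makes $C$ injective, so $k\le n$. Put
$$p=\frac{k}{2n},\qquad\ell=\lceil\log(2000/p)\rceil,\qquad J=\lfloor\log(\delta n)\rfloor.$$
We may assume $J\ge1$. Since $\ell=O(\log(2n/k))$, it suffices to derive a contradiction from
$$q(\ell+8+2C_0)\le J/100.\tag{7}$$

Let $W\subseteq[n]$ contain each coordinate independently with probability $p$. We will show, for every $x$ and $i$, how to recover $x_i$ from $(W,C(x)|_W)$ with probability at least $0.9$.

This gives the contradiction. For uniform $x$, the sample carries at most $pn=k/2$ bits of information about $x$. By Fano's inequality it must carry at least $(1-H_2(0.1))k>k/2$ bits, where $H_2$ is binary entropy.

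### 4.1 A short list of guesses

Fix $i$. Let $\mu_x(u)$ be the probability that $D^{C(x)}(i)$ queries $u$, and put $T=\{\mu_x:x\in\{0,1\}^k\}$.

Once its coins are fixed, the decoder is a decision tree with at most $2^q$ leaves. For a leaf with query set $A$, the sum $\sum_{u\in A}g_u$ is a centered Gaussian of variance at most $q$. The expected maximum over the leaves is thus at most $\sqrt{2q\ln(2^q)}\le2q$. Averaging over the coins gives
$$\mathbb E\max_x\langle g,\mu_x\rangle\le2q.\tag{8}$$

Take the sets $T_r$ from Talagrand's theorem. For $1\le r\le J$, write $N=2^r$. A **kernel of level $r$** is a set of the form
$$K=\{u:\pi(u)\ge1/(2N)\},\qquad\pi\in T_r,$$
that has size at most $N$. A **guess** is a kernel together with an assignment of bits to it. There are at most $4^N$ guesses of level $r$, and the list of guesses does not depend on $x$.

**Lemma 11.** For every $x$ there are a level $r\le J$ and a kernel $K$ of that level such that a run of $D^{C(x)}(i)$ is *good* with probability at least $0.9$. A run is good if it outputs $x_i$ and its distinct queries $u_1,u_2,\dots$ outside $K$, listed in nonincreasing order of $\mu_x$, satisfy
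$$\mu_x(u_s)\le2^{-r-s\ell}\qquad\text{for all }s.\tag{9}$$

*Proof.* Write $\mu=\mu_x$, and call $\log(1/\mu(u))$ the *height* of $u$. Let $A$ be the query set of a run. Call an integer $r$ *crowded* for $A$ if, for some $s\ge1$, at least $s$ elements of $A$ have height in $[r,r+s\ell)$.

At most $\ell q$ positive integers are crowded. To see this, take the least crowded integer and a witnessing interval. Then take the least crowded integer beyond that interval, and continue. The resulting intervals are disjoint and cover all the crowded integers. An interval containing $s\ell$ integers contains the heights of at least $s$ elements of $A$, and $|A|\le q$.

Define
$$a_r=2^{r/2}\min_{\pi\in T_r}\|\mu-\pi\|_2,\qquad b_r=2^{-r}\,|\{u:\mu(u)\ge2^{-r}/4\}|,\qquad c_r=\Pr[r\text{ is crowded}].$$
We have $\sum_ra_r\le2C_0q$ by (8), and $\sum_rc_r\le\ell q$ by the preceding paragraph. Summing a geometric series for each $u$ gives $\sum_rb_r\le8\sum_u\mu(u)\le8q$. By (7), some $r\in[J]$ has $a_r,b_r,c_r\le1/100$.

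For this $r$, choose $\pi\in T_r$ with $\|\mu-\pi\|_2^2\le10^{-4}/N$. Put $K=\{u:\pi(u)\ge1/(2N)\}$. Each $u\in K$ has either $\mu(u)\ge1/(4N)$ or $|\mu(u)-\pi(u)|\ge1/(4N)$. Hence
$$|K|\le b_rN+16N^2\|\mu-\pi\|_2^2\le N,$$
so $K$ is a kernel.

If $u\notin K$ and $\mu(u)\ge1/N$, then $\mu(u)-\pi(u)\ge\mu(u)/2$. Therefore $\mu(u)\le4N(\mu(u)-\pi(u))^2$. The probability of querying any such $u$ is thus at most $4\cdot10^{-4}$.

If a run queries no such $u$ and $r$ is not crowded, then (9) holds. So a run is good with probability at least $1-0.01-0.01-0.0004>0.9$. ∎

### 4.2 Decoding from the sample

Fix a guess of level $r$, with kernel $K$, and a bit $b$. Let $w$ be $C(x)$ overwritten on $K$ by the guess. For $P\subseteq[n]\setminus K$, define
$$\nu(P)=\Pr[D^w(i)=b\text{ and its set of queries outside }K\text{ is }P],$$
$$\hat\nu(P)=\nu(P)\,p^{-|P|}\,\mathbf 1[P\subseteq W].$$
The number $\nu(P)$ is determined by the guess, $b$ and $C(x)|_P$. So $\hat\nu$ can be computed from the sample. Define
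$$\mathrm{score}=\sum_{\substack{(P_1,\dots,P_N)\\ \text{pairwise disjoint}}}\ \prod_{j=1}^N\hat\nu(P_j),$$
where the tuples are ordered and the empty set may be repeated. Counting disjoint tuples to control an upper tail is a device of Erdős and Tetali [16].

Say that $b$ is **certified** if some guess, at some level $r\le J$, has score at least $4^{-N}$, where $N=2^r$. We output a certified bit if there is one.

**The wrong bit is rarely certified.** Let $b\neq x_i$. Since $|K|\le2^J\le\delta n$, soundness gives $\sum_P\nu(P)\le1/100$. Disjoint sets are sampled independently, so the expected score is at most $100^{-N}$. By Markov's inequality and a union bound over the guesses, $b$ is certified with probability at most
$$\sum_{r\ge1}(16/100)^{2^r}<0.03.$$

**The right bit is usually certified.** Let $b=x_i$. Take the kernel from Lemma 11 with its true assignment, so that $w=C(x)$. Let $\nu_0\le\nu$ count only good runs, and define $\hat\nu_0$ accordingly. Put
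$$\Xi=\sum_{P\cap P'\ne\varnothing}\nu_0(P)\nu_0(P')\,p^{-|P\cap P'|}.$$

Fix $P=\{u_1,u_2,\dots\}$ satisfying (9). If $u_s$ is the last element of $P$ that lies in $P'$, then $|P\cap P'|\le s$. The sets containing $u_s$ have total $\nu_0$-weight at most $\mu_x(u_s)$. Therefore
$$\Xi\le\sum_{s\ge1}2^{-r-s\ell}p^{-s}\le\frac1{1999N}.$$

Consider the random variables
$$\Sigma_1=\sum_P\hat\nu_0(P),\qquad\Sigma_2=\sum_{P\cap P'\ne\varnothing}\hat\nu_0(P)\hat\nu_0(P').$$
We have $\mathbb E\Sigma_1\ge0.9$, $\operatorname{Var}\Sigma_1\le\Xi$ and $\mathbb E\Sigma_2=\Xi$. By Chebyshev's and Markov's inequalities, with probability at least $0.96$,
$$\Sigma_1\ge3/4\qquad\text{and}\qquad\Sigma_2\le1/(16N).$$

Assume both bounds hold. Discard each $P$ for which the sets meeting $P$ have total $\hat\nu_0$-weight greater than $1/(4N)$. The discarded weight is at most $4N\Sigma_2\le1/4$, so weight at least $1/2$ remains.

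Now choose $P_1,\dots,P_N$ successively among the remaining sets. Each earlier choice excludes weight at most $1/(4N)$, so weight at least $1/4$ is available at every step. The score is therefore at least $4^{-N}$.

With probability greater than $0.9$, then, $x_i$ is the only certified bit. This proves Theorem 2. ∎

## 5. Answering most queries

### 5.1 Proof of Theorem 3

We use the following consequence of the parallel decoder for expander codes.

**Fact (Sipser–Spielman [17]).** For every $\varepsilon>0$ there are $\delta>0$ and $d$ such that, for every $n$, there are a binary linear code of length $n$ and codimension at most $\varepsilon n$, and a map $\Phi:\{0,1\}^n\to\{0,1\}^n$, with two properties. Each output bit of $\Phi$ depends on at most $d$ input bits. If $w$ is within distance $\delta n$ of a codeword $y$, then $\operatorname{dist}(\Phi(w),y)\le\operatorname{dist}(w,y)/2$.

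Here $\Phi$ is a constant number of decoding rounds. Arbitrary lengths are obtained by taking boundedly many copies of an expander code and setting leftover coordinates to zero, as in Proposition 10.

Intersect this code with the code of Section 3, using $\varepsilon/2$ for each. Constants in this subsection may depend on $\varepsilon$. With $\varepsilon_s$ and $\tau_s$ as in that construction, put
$$\vartheta_s=\tau_s\tau_{s+1}/2,\qquad\eta_s=(\lambda\varepsilon_s\tau_s\vartheta_s/3000)^2.$$

Let $w$ be within distance $\delta n$ of a codeword. Obtain $w^{(s)}$ by applying $\Phi$ to $w$ a total of $\lceil\log(1/\eta_s)\rceil$ times. Its error set $E_s$ has density at most $\eta_s$. Each of its bits can be computed with $((s+2)/\lambda)^{O(1)}$ queries to $w$.

For a coordinate $u$ with chain $(F_s)$, stage $s<s^*$ now consists of

- the stage-$s$ tests of Section 3, run on $w^{(s)}$;
- one comparison test, which rejects if $w^{(s)}$ and $w^{(s+1)}$ differ at a uniformly random point of $F_{s+1}$.

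The candidate answer is $w^{(s^*)}_u$.

**A wrong candidate is detectable.** Suppose that, for every $s$, every stage-$s$ test rejects with probability at most $\vartheta_s$. We claim that $\operatorname{dens}_{F_s}(E_s)\le\tau_s$ for all $s$.

This holds for $s=0$, since $\eta_0\le\tau_0$. If it holds for $s$, then Proposition 10(a) gives $\operatorname{dens}_{F_{s+1}}(E_s)\le\tau_{s+1}/2$. The comparison test then gives
$$\operatorname{dens}_{F_{s+1}}(E_{s+1})\le\tau_{s+1}/2+\vartheta_s\le\tau_{s+1}.$$
This proves the claim. At $s=s^*$ it says that the candidate is correct.

**Most coordinates are quiet.** Call $u$ *quiet* if, for every $s$, all its stage-$s$ tests reject with probability at most $\vartheta_s/1000$. For uniform $u$, Proposition 10(b) and concavity bound the expected maximum rejection probability at stage $s$ by
$$\sqrt{\eta_s}/\tau_s+\eta_s+\eta_{s+1}\le3\sqrt{\eta_s}/\tau_s=\lambda\varepsilon_s\vartheta_s/1000.$$
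By Markov's inequality, the fraction of coordinates that are not quiet is at most $\lambda\sum_s\varepsilon_s\le\lambda$.

**Distinguishing the two cases.** A union bound over the tests would cost a factor of $\log\log n$. We avoid it with a sequential procedure in the spirit of [18].

A *trial* of a stage-$s$ test consists of $\lceil5/\vartheta_s\rceil$ runs, and fails if any run rejects. For quiet $u$, every trial fails with probability at most $0.01$. If the candidate is wrong, the trials of some test fail with probability at least $0.99$.

For $s<s^*$ we have $(3/4)^s\log n\ge1$, so stage $s$ has at most $2(3/4)^s\log n$ tests. One trial of every test therefore costs at most
$$H=\log n\sum_s(3/4)^s\big((s+2)/\lambda\big)^{O(1)}\le\lambda^{-O(1)}\log n$$
queries in total.

Process the tests one at a time. For each test, run trials until its passes outnumber its failures. Output $\bot$ if the total number of queries would exceed $100H$. If all tests finish, output the candidate.

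If the candidate is wrong, the gambler's ruin formula shows that some test finishes with probability at most $1/99$. If $u$ is quiet, each test takes at most $1/0.98$ trials in expectation, so the budget is exceeded with probability at most $1/98$. A quiet coordinate has a correct candidate, so it is not lost. On a codeword, every trial passes. This proves Theorem 3. ∎

### 5.2 Proof of Corollary 4

A few lost bits could spoil most queries if those bits are probed often. We first spread out the probes.

Let $\ell=\lceil\log S\rceil$ and $M=\lfloor S/(t\ell^2)\rfloor$. If $M=0$, encode the table with any good code and read all of it. Otherwise, assume without loss of generality that no execution probes an address twice.

Fix the data. Call an address *hot* if a uniformly random query probes it with probability greater than $1/M$. There are at most $tM$ hot addresses. Store them, with their bits, in a balanced search tree, using a dummy root if there are none. To simulate a probe, search the tree, and read the original table only if the address is absent.

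Let $p_v$ be the expected number of visits to node $v$ during a random query. Then $p_v\le t$ and $\sum_vp_v=O(t\ell)$. Store $\max(1,\lceil p_vM\rceil)$ consecutive copies of each nonroot node, and $tM$ copies of the root at a fixed location. Each node records the location and number of the copies of its children. Each visit reads a uniformly random copy.

A node occupies $O(\ell)$ bits. The new table therefore has $S+O(tM\ell^2)=O(S)$ bits, and we pad it to a fixed length. An execution makes at most $t'=O(t\ell^2)$ probes. Over a random query and the choices of copies, each bit is read with probability at most $1/M$.

Encode this table systematically using Theorem 3 with $\varepsilon=1/2$. Choose its loss parameter, of order $\lambda/(t\ell^2)$, so that at most $\lambda M/10$ bits are lost. Reduce the corrector's error probabilities to $1/(10t')$. Simulate each probe with the corrector, and output $\bot$ if it aborts or if the simulation would exceed $t'$ probes. This uses $(t\log S/\lambda)^{O(1)}$ bit-probes.

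Consider the first deviation from the noiseless execution. The probability that it is an incorrectly decoded bit is at most $1/10$, which gives soundness. Without noise there is no deviation, which gives completeness.

Finally, the noiseless execution of a random query touches a lost bit with probability at most $\lambda/10$. So for all but a $\lambda$ fraction of the queries, this probability is at most $1/10$. Each of these queries is answered correctly with probability at least $4/5$. ∎
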